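\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\XX}{\mathfrak X}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title{Diffusion limits and the Bannai--Ito conjecture\\ on $P$- and $Q$-polynomial schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for some absolute constant $\varepsilon>0$, every symmetric $Q$-polynomial association scheme on $v$ points whose multiplicities are at most $\varepsilon v$ is $P$-polynomial and belongs to one of eight known families.
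Thus the implication from $Q$-polynomial to $P$-polynomial, conjectured by Bannai and Ito in 1984, holds for all schemes without a dominant eigenspace.
The proof passes to a diffusion limit and identifies it using the Riccati equation of isoparametric hypersurfaces and Loewner's theorem.
\end{abstract}

\section{Introduction}

A \textbf{symmetric association scheme} with $d$ classes partitions the ordered pairs of a finite set into symmetric relations whose adjacency matrices $A_0=I,A_1,\ldots,A_d$ span an algebra.
The primitive idempotents $E_0,\ldots,E_d$ form a second basis of this algebra, and their ranks $m_0,\ldots,m_d$ are the \textbf{multiplicities}.
They add up to the number $v$ of points.

The scheme is \textbf{$P$-polynomial} if its relations are the distance relations of a graph, which is then called \textbf{distance-regular}.
It is \textbf{$Q$-polynomial} if, in some ordering, each $E_j$ is an entrywise polynomial of degree $j$ in $E_1$.
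In the second case the columns of $E_1$ place the points on a sphere in $\R^{m_1}$, and the relations correspond to the angles that occur.
The pairs at the smallest positive angle form the \textbf{nearest-neighbour graph}.

The first property is combinatorial and the second is spectral.
Nevertheless, Bannai and Ito conjectured that they are equivalent for primitive schemes with sufficiently many classes \cite[p.~312]{BannaiIto}.
Much is known about schemes that have both properties, beginning with Leonard's description of their parameters \cite{Leonard}; see \cite{vDKT}, and \cite{LMMST} for recent work.
The $Q$-polynomial property alone is less well understood.
Suzuki studied imprimitivity and multiple orderings \cite{Suzuki1,Suzuki2}.
Martin and Williford showed that only finitely many $Q$-polynomial schemes have a given $m_1>2$ \cite{MartinWilliford}, and there are classifications for very small $m_1$, such as \cite{Zhao}.
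Greaves and Zhu recently proved that the multiplicities are log-concave, which settled another conjecture of Bannai and Ito \cite{GreavesZhu}.

We show that the size of the largest multiplicity can by itself force the $P$-polynomial property.
Call a scheme \textbf{elementary} if it is the distance scheme of a polygon, a Hamming graph, a Doob graph, a Johnson graph, a halved cube, a folded cube, a folded halved cube, or a folded Johnson graph.

\begin{theorem}\label{thm:main}
There is an absolute constant $\varepsilon>0$ with the following property.
Let $(\XX,\mathfrak R)$ be a symmetric $Q$-polynomial association scheme on $v$ points such that
\[
 m_j\leqslant\varepsilon v\qquad(0\leqslant j\leqslant d).
\]
Then $(\XX,\mathfrak R)$ is $P$-polynomial with respect to its nearest-neighbour graph, and it is elementary.
\end{theorem}

Theorem~\ref{thm:main} assumes nothing about primitivity, valencies or automorphisms, and $m_1$ is not fixed.
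Each of the eight families has members with $\max_j m_j/v$ arbitrarily small, so none can be omitted.
The hypothesis cannot be weakened to ``$d$ is large'', because of imprimitive examples such as the double covers of Moorhouse and Williford \cite{MoorhouseWilliford}.
The theorem does not settle the whole Bannai--Ito conjecture: it says nothing about the implication from $P$ to $Q$, and it reduces the implication from $Q$ to $P$ to schemes having an eigenspace of dimension greater than $\varepsilon v$.
Our argument uses compactness and gives no value for $\varepsilon$.

The proof regards the Krein array as a birth--death chain whose stationary distribution is $(m_j/v)$.
When these probabilities are uniformly small, the chain approximates a diffusion $\partial_x^2-U'(x)\partial_x$ on an interval.
Its generator is a sum of squares of commuting derivations of the full matrix algebra, and for this reason $x$ behaves like the distance function of an isoparametric hypersurface in a flat space.
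The Riccati equation for the principal curvatures shows that $U'$ is operator monotone.
Together with an analysis at the boundary, this leaves only the Hermite, Laguerre and Jacobi diffusions.
Their eigenfunctions are polynomials, and the integrality of the intersection numbers transfers this fact back to the scheme.

The ingredients come from several places.
We use the calculus of Bakry and \'Emery \cite{BakryEmery}, studied for birth--death chains in \cite{HuaMunch}, and the description of noncommutative Dirichlet forms by derivations \cite{CiprianiSauvageot}.
The Riccati argument is modelled on the Euclidean theory of Levi-Civita and Segre; see \cite{CecilRyan}.
Connett and Schwartz used a passage to a differential operator to characterise the Jacobi hypergroups \cite{ConnettSchwartz}.

Combining Theorem~\ref{thm:main} with \cite{GreavesZhu} strengthens unimodality to geometric growth and decay at a universal rate.

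\begin{corollary}[Growth gap]\label{cor:growth}
There is an absolute positive integer $t$ such that, if $m_e$ is a largest multiplicity of a non-elementary $Q$-polynomial scheme, then
\[
 m_{j-t}\leqslant \tfrac12 m_j\quad(t\leqslant j\leqslant e)
 \qquad\text{and}\qquad
 m_{j+t}\leqslant \tfrac12 m_j\quad(e\leqslant j\leqslant d-t).
\]
\end{corollary}

In particular, $v$ is at least exponential in $d$ for all $Q$-polynomial schemes other than polygons; for the elementary ones this is clear by inspection.
Since $v\leqslant\binom{m_1+d}{d}$, the finiteness theorem of Martin and Williford follows.

The second consequence concerns the spherical embedding.
Here $q_{ij}^k$ denotes a Krein parameter, and a scheme is \textbf{$Q$-bipartite} if $q_{1j}^j=0$ for all $j$, that is, if its embedding is antipodal.

\begin{corollary}[Angle gap]\label{cor:angle}
There is an absolute constant $c>0$ such that the smallest angle $\vartheta$ of a non-elementary $Q$-polynomial scheme satisfies
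\[
 1-\cos\vartheta\geqslant c\min_{0\leqslant j\leqslant d}\bigl(1-q_{1j}^j/m_1\bigr).
\]
In particular, every $Q$-bipartite scheme whose smallest angle is below an absolute constant is elementary.
\end{corollary}

Section~\ref{sec:schemes} introduces the birth--death chain and gives a local criterion for the $P$-polynomial property.
Section~\ref{sec:limit} constructs and identifies the limit diffusion.
Section~\ref{sec:proofs} returns to finite schemes and proves the results stated above.

\section{\texorpdfstring{$Q$-polynomial}{Q-polynomial} association schemes}\label{sec:schemes}

Background for this section can be found in \cite{BannaiIto,BCN}.
Let $(\XX,\mathfrak R)$ be a symmetric scheme with real Bose--Mesner algebra $\cA$ and $Q$-polynomial ordering $E_0=v^{-1}J,E_1,\ldots,E_d$.
The \textbf{intersection numbers} and \textbf{Krein parameters} are defined by
\[
 A_iA_j=\sum_l p_{ij}^lA_l,\qquad E_i\circ E_j=\frac1v\sum_l q_{ij}^lE_l,
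\]
where $\circ$ is the entrywise product.
Write $k_i$ for the valency of $A_i$, and put $m=m_1$.
We have $\sum_l q_{1l}^j=m$ and $m_jq_{1l}^j=m_lq_{1j}^l$.
The number $q_{1l}^j$ is zero if $|j-l|>1$ and positive if $|j-l|=1$.
The matrix $E_1$ takes different values on different relations.

We identify $f=\sum_jf(j)E_j\in\cA$ with a function on $\{0,\ldots,d\}$, and put
\[
 \Delta f(j)=f(j+1)-f(j),\qquad \mu_j=m_j/v,\qquad s_j=\mu_0+\cdots+\mu_j.
\]
With $\tau=v^{-1}\Tr$, we have $\tau(f)=\sum_j\mu_jf(j)$.

The following known results are needed only at the end of the proof.

\begin{proposition}[{\cite[Section~III.7]{BannaiIto}, \cite[Sections~5.5.2--5.5.5]{vDKT}}]\label{prop:known}
Consider a $Q$-polynomial distance-regular graph of diameter $d\geqslant34$ that is not a polygon, with eigenvalues $\theta_0,\ldots,\theta_d$ in $Q$-polynomial order.
\begin{enumerate}
\item[(i)] The $\theta_j$ are integers.
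\item[(ii)] If $\theta_{j-1}-2\theta_j+\theta_{j+1}$ is independent of $j$, then the distance scheme of the graph is elementary.
\end{enumerate}
\end{proposition}

Part~(ii) is the classification of types II, IIA, IIB and IIC, which combines work of Egawa, Terwilliger, Neumaier, Bussemaker, Metsch, Gavrilyuk and Koolen.

\subsection{A Laplacian on the matrix algebra}

Fix a scale $\rho>0$, and choose vectors $\hat x\in\R^m$ $(x\in\XX)$ with Gram matrix $\frac{\rho v}{2m}E_1$.
Order the relations so that the squared distances $|\hat x-\hat y|^2$ on them are
\[
 0=\lambda_0<\lambda_1<\cdots<\lambda_d.
\]
Thus $A_1$ is the nearest-neighbour graph and $\lambda_1=\rho(1-\cos\vartheta)$.

For $1\leqslant u\leqslant m$, let $D_u$ be the diagonal matrix listing the $u$th coordinates of the vectors $\hat x$.
On $\Mat_{\XX}(\C)$, define
\[
 \partial_uM=\ii[D_u,M],\qquad L=\sum_u\partial_u^2.
\]
The $\partial_u$ are commuting derivations, they preserve Hermitian matrices, and $\tau(\partial_uM)=0$.
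Since $[LM]_{xy}=-|\hat x-\hat y|^2M_{xy}$, the matrices $\phi_i=A_i/\sqrt{k_i}$ form an orthonormal basis of $\cA$ with
\[
 L\phi_i=-\lambda_i\phi_i,\qquad \phi_i(0)=\sqrt{k_i}.
\]

Put $b_j=\rho q_{1,j+1}^j/m$, $c_j=\rho q_{1,j-1}^j/m$ and $w_j=\mu_jb_j=\mu_{j+1}c_{j+1}$.
Terms whose indices are out of range are omitted.
From $LM=\rho(\frac vmE_1-J)\circ M$, we obtain, for $f\in\cA$,
\begin{equation}\label{eq:flux}
 Lf(j)=b_j\Delta f(j)-c_j\Delta f(j-1),
 \qquad
 w_j\Delta f(j)=\sum_{l\leqslant j}\mu_lLf(l).
\end{equation}
For $f,h\in\cA$, let
\[
 \Gamma(f,h)=\tfrac12\bigl(L(fh)-fLh-hLf\bigr)=\sum_u(\partial_uf)(\partial_uh),
\]
and let $\cE(f)=-\tau(fLf)$ be the \textbf{energy} of $f$. Then
\begin{equation}\label{eq:gamma}
 2\mu_j\Gamma(f,f)(j)=w_j\Delta f(j)^2+w_{j-1}\Delta f(j-1)^2,
 \qquad \cE(f)=\sum_jw_j\Delta f(j)^2.
\end{equation}
The Leibniz rule gives the Bochner identity
\begin{equation}\label{eq:bochner}
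 \tfrac12L\Gamma(f,f)-\Gamma(f,Lf)=\sum_{a,b}(\partial_a\partial_bf)^2\geqslant0.
\end{equation}

\begin{lemma}\label{lem:monotone}
The function $A_1$ is strictly monotone.
For $t\geqslant0$, the operator $e^{tL}$ preserves non-increasing functions.
\end{lemma}

\begin{proof}
By \eqref{eq:flux},
\[
 \Delta Lf(j)=b_{j+1}\Delta f(j+1)-(b_j+c_{j+1})\Delta f(j)+c_j\Delta f(j-1).
\]
So $L$ acts on differences by an irreducible matrix with non-negative off-diagonal entries, whose exponentials are non-negative.
Its largest eigenvalue is $-\lambda_1$, with eigenvector $\Delta A_1$.
Apply the Perron--Frobenius theorem.
\end{proof}

For $0\leqslant j<d$, define
\[
 g_j=\frac1{2\mu_j}\Bigl(\frac{s_j^2}{w_j}+\frac{s_{j-1}^2}{w_{j-1}}\Bigr).
\]

\begin{lemma}\label{lem:curvature}
For $0\leqslant j<d$ and $f\in\cA$, the following hold.
\begin{enumerate}
\item[(i)] $g_0\leqslant g_1\leqslant\cdots\leqslant g_{d-1}$.
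\item[(ii)] $\sum_{l\leqslant j}\mu_l\bigl(f(l)-f(j+1)\bigr)^2\leqslant4g_j\cE(f)$.
\item[(iii)] $c_j\leqslant b_j+3c_{j+1}$.
\end{enumerate}
The mirror statements, obtained by reversing the order of $\{0,\ldots,d\}$, also hold.
\end{lemma}

\begin{proof}
Choose $T\in\cA$ with $\Delta T(l)=s_l/w_l$.
Then $LT(l)=1$ and $\Gamma(T,T)(l)=g_l$ for $l<d$.
For $l\leqslant d-2$ we have $\Gamma(T,LT)(l)=0$, and so $L\Gamma(T,T)(l)\geqslant0$ by \eqref{eq:bochner}.
Now (i) follows from \eqref{eq:flux}.

For (ii), let $h$ equal $f-f(j+1)$ on $\{0,\ldots,j\}$ and vanish elsewhere.
By the Cauchy--Schwarz inequality and \eqref{eq:gamma},
\begin{align*}
 \tau(h^2)=\tau(h^2LT)
 &=-\sum_lw_l\Delta T(l)\Delta h(l)\bigl(h(l)+h(l+1)\bigr)\\
 &\leqslant\cE(h)^{1/2}\Bigl(4\sum_{l\leqslant j}\mu_lg_lh(l)^2\Bigr)^{1/2}.
\end{align*}
Use (i) and $\cE(h)\leqslant\cE(f)$.

For (iii), take $f(l)=\max\{l-j,0\}$.
The left-hand side of \eqref{eq:bochner} at $j$ is then $\frac14b_j(b_j+3c_{j+1}-b_{j+1}-c_j)$.
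None of these arguments depends on the orientation of $\{0,\ldots,d\}$.
\end{proof}

\subsection{A local criterion}

The next lemma is a dual form of the local characterisations of $Q$-polynomial distance-regular graphs; compare \cite{JTZ}.

\begin{lemma}\label{lem:local}
Suppose that $d\geqslant3$, and that $A_2$ and $A_3$ are polynomials in $A_1$ of degrees $2$ and $3$.
Then the scheme is $P$-polynomial with respect to $A_1$.
Moreover, if $\theta_j=A_1(j)$ and $\beta+1=\lambda_3/(\lambda_2-\lambda_1)$, then $\theta_{j-1}-\beta\theta_j+\theta_{j+1}$ is independent of $j$.
\end{lemma}

\begin{proof}
Write $\theta=A_1$, and let $\mathcal P_p$ be the space of polynomials in $\theta$ of degree at most $p$.
By Lemma~\ref{lem:monotone}, $\dim\mathcal P_p=p+1$ for $p\leqslant d$.
For $p\geqslant1$, put
\[
 \nu_p(j)=b_j(\theta_{j+1}-\theta_j)^p+c_j(\theta_{j-1}-\theta_j)^p,
 \qquad\text{so that}\qquad
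 L\theta^p=\sum_{q=1}^p\binom pq\theta^{p-q}\nu_q.
\]
For $1\leqslant p\leqslant3$, the hypothesis gives $L\theta^p\in-\lambda_p\theta^p+\mathcal P_{p-1}$.
Hence $\nu_p\in\mathcal P_p$ for these $p$, and the coefficient of $\theta^3$ in $\nu_3$ is $-\lambda_3+3\lambda_2-3\lambda_1$.

Choose $f\in\cA$ with $\Delta f=(\Delta\theta)^3$.
Then $Lf=\nu_3$ lies in the span of $A_0,\ldots,A_3$, and therefore so does $f$.
Thus $f=Z(\theta)$ for a polynomial $Z$ of degree at most $3$, whose cubic coefficient $\zeta$ satisfies $1-\zeta=3(\lambda_2-\lambda_1)/\lambda_3\neq0$.
For $\delta=\theta_{j\pm1}-\theta_j\neq0$, the equation $Z(\theta_j+\delta)-Z(\theta_j)=\delta^3$ becomes
\begin{equation}\label{eq:quadratic}
 (1-\zeta)\delta^2=\tfrac12Z''(\theta_j)\delta+Z'(\theta_j).
\end{equation}
It follows that $(1-\zeta)\nu_{p+2}=\frac12Z''(\theta)\nu_{p+1}+Z'(\theta)\nu_p$ for $p\geqslant1$.
By induction, $\nu_p\in\mathcal P_p$ for all $p$, so $L$ preserves every $\mathcal P_p$.
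As the eigenvalues of $L$ on $\cA$ are simple, $\mathcal P_p$ is spanned by $p+1$ of the $A_i$ for each $p\leqslant d$.
This is the $P$-polynomial property.
The last assertion follows by adding the two roots of \eqref{eq:quadratic}.
\end{proof}

\section{The diffusion limit}\label{sec:limit}

We now fix a sequence of $Q$-polynomial schemes with $\max_j\mu_j\to0$, and suppress its index.
Limits along the sequence are taken with respect to a fixed non-principal ultrafilter.
The words ``eventually'' and ``bounded'' refer to a set in that ultrafilter.
We regard $f\in\cA$ as the step function on $(0,1)$ that equals $f(j)$ on $(s_{j-1},s_j]$, where $s_{-1}=0$.
Then $\tau(f)=\int_0^1f\,ds$.

\subsection{Construction of the limit}

For $0<j<d$, put $r_j=(w_j^{-1}+w_{j-1}^{-1})/(2\mu_j)$.
Choose the scale $\rho$ of each scheme so that the step function $(r_j)$ equals $1$ at $s=1/2$.

\begin{lemma}\label{lem:limit}
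\begin{enumerate}
\item[(i)] The step functions $(r_j)$ converge locally uniformly on $(0,1)$ to a positive continuous function $r$, and $(g_j)$ converges to $s^2r(s)$.
\item[(ii)] $\lim\lambda_1>0$.
\item[(iii)] If $\tau(f^2)$ and $\cE(f)$ are bounded, then $f$ converges locally uniformly to a continuous function $\bar f$.
If also $Lf\to h$ in $L^2(0,1)$, then
\begin{equation}\label{eq:limit-flux}
 \frac{d\bar f}{ds}=r(s)\int_0^sh=-r(s)\int_s^1h.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We have $s_{j-1}^2r_j\leqslant g_j\leqslant s_j^2r_j$.
So Lemma~\ref{lem:curvature}(i) and its mirror give, for $0<j\leqslant l<d$,
\[
 \Bigl(\frac{s_{j-1}}{s_l}\Bigr)^2\leqslant\frac{r_l}{r_j}\leqslant\Bigl(\frac{1-s_{j-1}}{1-s_l}\Bigr)^2.
\]
This proves (i).
Part~(ii) follows by applying Lemma~\ref{lem:curvature}(ii) and its mirror to $\phi_1$ at $s=1/2$.

By (i), the sum of $w_j^{-1}$ over those $j$ with $s_j\in[s,s']$ converges to $\int_s^{s'}r$, uniformly for $s,s'$ in compact subsets of $(0,1)$.
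Hence
\[
 |f(s')-f(s)|^2\leqslant\cE(f)\Bigl(\int_s^{s'}r+o(1)\Bigr),
\]
which gives the convergence in (iii).
Finally, \eqref{eq:limit-flux} is the limit of \eqref{eq:flux}, together with $\tau(Lf)=0$.
\end{proof}

\subsection{Smooth tensors}

The derivatives $\partial_uf$ do not belong to $\cA$, and their number $m$ may be unbounded.
We therefore need estimates that do not depend on $m$.

A \textbf{tensor} of order $p$ assigns to each scheme in the sequence an array $Z=(Z_{u_1\cdots u_p})$ of matrices in $\Mat_\XX(\C)$, with indices in $\{1,\ldots,m\}$.
Dividing the $p$ positions into row positions and column positions turns $Z$ into a block matrix.
Let $\|Z\|$ be the largest operator norm of these $2^p$ block matrices.
Let $\|Z\|_2$ be the norm associated with the inner product $\langle Z,Z'\rangle=\sum_{\mathbf u}\tau(Z_{\mathbf u}^*Z'_{\mathbf u})$.

A \textbf{product} $ZZ'$ is formed by multiplying entries in this order, after pairing some indices of $Z$ with distinct indices of $Z'$, and summing over the paired indices.
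The pairing may be empty.
Every block matrix of $ZZ'$ factors as $(\mathbf Z\otimes I)(I\otimes\mathbf Z')$ for suitable block matrices $\mathbf Z$ of $Z$ and $\mathbf Z'$ of $Z'$.
This and the usual inequalities for the Hilbert--Schmidt norm give $\|Z\|_2\leqslant\|Z\|$ and
\begin{equation}\label{eq:norms}
 \|ZZ'\|\leqslant\|Z\|\|Z'\|,\qquad
 \|ZZ'\|_2\leqslant\min\bigl\{\|Z\|\|Z'\|_2,\ \|Z\|_2\|Z'\|\bigr\}.
\end{equation}

We let $L$ act on each entry, and write $\nabla Z=(\partial_uZ)_u$ for the gradient, a tensor of order $p+1$.
Call $Z$ \textbf{smooth} if $\|L^qZ\|$ is bounded for each $q\geqslant0$.
Call it \textbf{negligible}, written $Z\approx0$, if it is smooth and $\|Z\|_2\to0$.
Let $\cD$ be the set of smooth tensors of order zero that lie in $\cA$.

\begin{lemma}\label{lem:calculus}
\begin{enumerate}
\item[(i)] Smooth tensors are closed under $L$, $\nabla$ and products.
\item[(ii)] Negligible tensors are closed under $L$, $\nabla$ and products with smooth tensors.
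\item[(iii)] If $h\in\cA$ has $\|h\|$ bounded and $\chi\in C_c^\infty(0,\infty)$, then $\int\chi(t)e^{tL}h\,dt\in\cD$.
\item[(iv)] If $f\in\cD$ and $\psi\in C_c^\infty(\R)$, then $\psi(f)\in\cD$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi_1,\ldots,\xi_m$ be independent centred Gaussian variables of variance $2t$.
Let $Z^\xi$ be obtained by conjugating every entry of $Z$ by the unitary matrix $\exp(\ii\sum_u\xi_uD_u)$.
Then
\[
 e^{tL}Z=\mathbb E[Z^\xi],\qquad \partial_ue^{tL}Z=(2t)^{-1}\mathbb E[\xi_uZ^\xi].
\]
The first formula gives $\|e^{tL}Z\|\leqslant\|Z\|$.
For a block matrix $\mathbf Z$ of $Z$ and a vector $\mathbf y$, Bessel's inequality gives
\[
 \sum_u\bigl|\mathbb E[\xi_u\mathbf Z^\xi\mathbf y]\bigr|^2\leqslant2t\,\mathbb E|\mathbf Z^\xi\mathbf y|^2\leqslant2t\|Z\|^2|\mathbf y|^2.
\]
This bounds the block matrices of $\nabla e^{tL}Z$ in which $u$ is a row index, and taking adjoints bounds the others.
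Thus $\|\nabla e^{tL}Z\|\leqslant(2t)^{-1/2}\|Z\|$.
Since $Z=\int_0^\infty e^{-t}e^{tL}(Z-LZ)\,dt$, we deduce that $\|\nabla Z\|\leqslant2\|Z-LZ\|$.
As $\nabla$ commutes with $L$, it preserves smoothness.
For products, use \eqref{eq:norms} and iterate
\begin{equation}\label{eq:leibniz}
 L(ZZ')=(LZ)Z'+2\sum_u(\partial_uZ)(\partial_uZ')+Z(LZ').
\end{equation}

Part~(ii) follows from \eqref{eq:norms} and the inequalities $\|\nabla Z\|_2^2\leqslant\|Z\|_2\|LZ\|_2$ and $\|LZ\|_2^2\leqslant\|Z\|_2\|L^2Z\|_2$.
Part~(iii) follows by integrating by parts in $t$.

For (iv), we have
\[
 \partial_ue^{\ii tf}=\ii t\int_0^1e^{\ii tt'f}(\partial_uf)e^{\ii t(1-t')f}\,dt'.
\]
Iterating expresses $L^qe^{\ii tf}$ through integrals of products of unitary matrices and tensors $\nabla^pL^{q'}f$.
Hence $\|L^qe^{\ii tf}\|\leqslant C_q(1+|t|)^{2q}$, and Fourier inversion completes the proof.
\end{proof}

The hypothesis $\max_j\mu_j\to0$ makes this calculus commutative in the limit.
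Write $[Z,Z']$ for the tensor with entries $[Z_{\mathbf u},Z'_{\mathbf u'}]$.

\begin{lemma}\label{lem:commute}
If $f,h\in\cD$ and $p,q\geqslant0$, then $[\nabla^ph,\nabla^qf]\approx0$.
\end{lemma}

\begin{proof}
We use induction on $n=p+q$, the case $n=0$ being trivial.
Put $\omega_{jl}=\sum_u\|E_jD_uE_l\|_2^2$.
Since $E_j(\partial_uf)E_l=\ii(f(l)-f(j))E_jD_uE_l$, every $f\in\cA$ satisfies $\cE(f)=\sum_{j,l}\omega_{jl}(f(l)-f(j))^2$.
Comparison with \eqref{eq:gamma} gives $2\omega_{j,j+1}=w_j$, and $\omega_{jl}=0$ for $|j-l|>1$.
Therefore
\[
 \|[h,\nabla f]\|_2^2=\sum_jw_j\Delta f(j)^2\Delta h(j)^2
 \leqslant2\|\Gamma(f,f)\|\sum_j\mu_j\Delta h(j)^2.
\]
The last sum tends to zero, because $h$ is bounded and converges locally uniformly to a continuous function.
This settles $n=1$.

Let $n\geqslant2$.
Differentiating $[h,\nabla^{n-1}f]\approx0$ gives $[h,\nabla^nf]\approx-[\nabla h,\nabla^{n-1}f]$.
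By induction, $h$ commutes with both $\nabla h$ and $\nabla^{n-1}f$ up to negligible tensors.
So $[h,[h,\nabla^nf]]\approx0$.
As $h$ is Hermitian,
\[
 \|[h,\nabla^nf]\|_2^2=\bigl\langle\nabla^nf,[h,[h,\nabla^nf]]\bigr\rangle\to0.
\]
This is the case $p=0$.
The cases $p=1,\ldots,n$ follow in turn by differentiating $[\nabla^{p-1}h,\nabla^{n-p}f]\approx0$.
\end{proof}

\subsection{The Riccati equation}

Let $\bar\cD$ be the algebra of limits of elements of $\cD$.
By Lemma~\ref{lem:limit}, it consists of bounded $C^1$ functions, and $\overline{Lf}=\cL\bar f$, where $\cL=\frac d{ds}\frac1r\frac d{ds}$.
Introduce the coordinate $x=\int_{1/2}^s\sqrt r$, which ranges over an open interval $\Omega$, and write $ds=e^{-U(x)}dx$.
From now on, primes on functions denote derivatives in $x$.
Then
\[
 \cL f=e^U(e^{-U}f')',\qquad \overline{\Gamma(f,h)}=\bar f'\bar h'.
\]
In particular, $f'h'\in\bar\cD$ whenever $f,h\in\bar\cD$.

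\begin{lemma}\label{lem:regular}
The function $U$ and all functions in $\bar\cD$ are $C^\infty$ on $\Omega$.
Moreover, $C_c^\infty(\Omega)\subseteq\bar\cD$.
\end{lemma}

\begin{proof}
Fix $s_*\in(0,1)$.
Let $h$ be the indicator function of $\{0,\ldots,j\}$, where $s_j\to s_*$, and let $f=\int\chi(t)e^{tL}h\,dt$ for a non-zero $\chi\geqslant0$ in $C_c^\infty(0,\infty)$.
Then $f\in\cD$, and $f$ is monotone by Lemma~\ref{lem:monotone}.
We claim that $\bar f$ has non-zero derivative at $s_*$.
By \eqref{eq:limit-flux}, it suffices to show that
\[
 -\tau(hLf)=\sum_i\lambda_i\,\tau(h\phi_i)^2\int\chi(t)e^{-t\lambda_i}\,dt
\]
has a positive limit.
Define $\tilde h\in\cA$ by $\tau(\tilde h)=0$, with $\Delta\tilde h(l)=-w_l^{-1}$ when $s_l$ lies in a fixed compact neighbourhood of $s_*$, and $\Delta\tilde h(l)=0$ otherwise.
Then $\tilde h$ and its energy are bounded, and $\lim\tau(h\tilde h)>0$.
The part of $\tilde h$ with $\lambda_i>B$ has squared norm at most $\cE(\tilde h)/B$.
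So, for a large fixed $B$, the part of $h$ with $0<\lambda_i\leqslant B$ does not tend to zero.
The claim follows from Lemma~\ref{lem:limit}(ii).

Near $s_*$, use $y=\bar f$ as a coordinate.
For $h\in\bar\cD$, the derivative $dh/dy=h'y'/y'^2$ is a quotient of elements of $\bar\cD$.
By induction, every element of $\bar\cD$ is a $C^\infty$ function of $y$.
So is $x$, because $dx/dy=\pm(y'^2)^{-1/2}$.
The derivative of $\log|e^{-U}y'|$ is $\cL y/y'$, so $U$ is also $C^\infty$.
Finally, $y$ is monotone on all of $\Omega$.
Hence every $C^\infty$ function supported sufficiently near $s_*$ has the form $\psi(y)$, and lies in $\bar\cD$ by Lemma~\ref{lem:calculus}(iv).
Now use a partition of unity.
\end{proof}

We use Loewner's theorem with the local criterion of Dobsch and Donoghue.

\begin{proposition}[\cite{Donoghue,Simon}]\label{prop:loewner}
Let $F$ be a real $C^\infty$ function on an open interval $\Omega$.
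Suppose that the matrix
\[
 \bigl[F^{(p+q-1)}(x)/(p+q-1)!\bigr]_{1\leqslant p,q\leqslant n}
\]
is positive semidefinite for all $n$ and all $x\in\Omega$. Then
\begin{equation}\label{eq:pick}
 F(x)=\alpha x+\alpha_0+\int_\R\Bigl(\frac1{t-x}-\frac t{1+t^2}\Bigr)d\nu(t),
\end{equation}
where $\alpha\geqslant0$, $\alpha_0\in\R$, and $\nu$ is a positive measure with $\nu(\Omega)=0$ and $\int(1+t^2)^{-1}d\nu<\infty$.
\end{proposition}

The next result is the key step.

\begin{theorem}\label{thm:pick}
The function $F=U'$ has a representation \eqref{eq:pick}.
\end{theorem}

\begin{proof}
Let $\Omega_0$ be an open interval with compact closure in $\Omega$.
Choose $Y\in\cD$ with $\bar Y=x$ on $\Omega_0$, and let $\eta\in\cD$ have limit in $C_c^\infty(\Omega_0)$.
Write $Y_u=\partial_uY$, $Y_{ab}=\partial_a\partial_bY$, and so on.
Let $H=(Y_{ab})$ be the Hessian, which is a Hermitian block matrix.
For $p\geqslant2$, let $\sigma_p=\sum_a(H^p)_{aa}$.
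This is a product of smooth tensors, and so it is smooth.
Finally, put
\[
 G=\Gamma(Y,Y)=\sum_uY_u^2,\qquad \mathsf NZ=\sum_uY_u\partial_uZ.
\]

We first note that $\eta Z\approx0$ implies $\eta\nabla Z\approx0$ for smooth $Z$.
Indeed, differentiating and multiplying by $\eta$ gives $\eta^2\nabla Z\approx0$, by Lemma~\ref{lem:commute}, and $\|\eta\nabla Z\|_2^2=\langle\nabla Z,\eta^2\nabla Z\rangle$.
Since $\eta(G-1)\approx0$, it follows that $\eta\nabla^2G\approx0$.

We have
\[
 \partial_a\partial_bG=\sum_u\bigl(Y_uY_{uab}+Y_{uab}Y_u+Y_{ua}Y_{ub}+Y_{ub}Y_{ua}\bigr).
\]
Apply $L$ to the negligible tensors $[Y,Y_{ab}]$ and $[Y_a,Y_b]$.
By \eqref{eq:leibniz} and Lemma~\ref{lem:commute}, this gives
\[
 \sum_u[Y_u,Y_{uab}]\approx0,\qquad\sum_u[Y_{ua},Y_{ub}]\approx0.
\]
Hence $\nabla^2G\approx2\mathsf NH+2H^2$, and we obtain the Riccati equation
\[
 \eta\,\mathsf NH\approx-\eta H^2.
\]
Expand $\mathsf N\sigma_p$ by the Leibniz rule.
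By Lemmas~\ref{lem:calculus}(ii) and~\ref{lem:commute}, the factor $\eta Y_u$ can be moved past each factor $H$ with negligible error.
Thus
\begin{equation}\label{eq:riccati}
 \eta\,\mathsf N\sigma_p\approx-p\,\eta\,\sigma_{p+1}\qquad(p\geqslant2).
\end{equation}

Let $S_p$ be the weak limit in $L^2(0,1)$ of the bounded step functions $j\mapsto\tau(E_j\sigma_p)/\mu_j$.
Since $\tau\circ\partial_u=0$,
\[
 \tau(\eta\,\mathsf N\sigma_p)=-\tau\bigl((\Gamma(\eta,Y)+\eta LY)\sigma_p\bigr)
 \longrightarrow-\int(\bar\eta e^{-U})'S_p\,dx.
\]
So \eqref{eq:riccati} says that $S_p'=-pS_{p+1}$ on $\Omega_0$, in the sense of distributions.
Since $\cL x=-U'$, the Bochner identity \eqref{eq:bochner} gives $S_2=U''$ on $\Omega_0$.
Therefore
\[
 S_p=(-1)^pF^{(p-1)}/(p-1)!\qquad(p\geqslant2).
\]

For real $z_1,\ldots,z_n$, the matrix $\sum_{p,q}z_pz_q\sigma_{p+q}$ is the sum of the diagonal blocks of $(\sum_pz_pH^p)^2$, and so it is positive semidefinite.
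Hence $\sum_{p,q}z_pz_qS_{p+q}\geqslant0$ on $\Omega_0$.
Replacing $z_p$ by $(-1)^pz_p$ verifies the hypothesis of Proposition~\ref{prop:loewner}.
\end{proof}

\subsection{Identification of the limit}

\begin{lemma}\label{lem:boundary}
At each finite endpoint of $\Omega$, the measure $\nu$ in \eqref{eq:pick} is symmetric about that point, and the right-hand side of \eqref{eq:pick} is odd about it.
\end{lemma}

\begin{proof}
After a translation and possibly a reflection, we may assume that $\Omega=(0,\ell)$ with $\ell\leqslant\infty$, and that the endpoint is $0$.
Put $\gamma=\nu(\{0\})$, so that $xF(x)\to-\gamma$ as $x\downarrow0$.
As $U$ is convex, $e^{-U}$ is bounded near $0$.
L'H\^opital's rule gives
\[
 e^{U(x)}\int_0^xt^ne^{-U(t)}\,dt\sim\frac{x^{n+1}}{n+1+\gamma}\qquad(n\geqslant0).
\]
By \eqref{eq:limit-flux}, each $h\in\bar\cD$ satisfies $h'=e^U\int_0^xe^{-U}\cL h$.
Hence $|h'|\leqslant Cx\|\cL h\|_\infty$ near $0$, and $h$ extends continuously to $0$.
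By induction on $n$, there are constants $\kappa_n>0$ such that
\begin{equation}\label{eq:order}
 h(x)=\bigl(\kappa_n\cL^nh(0)+o(1)\bigr)x^{2n}
 \quad\text{whenever } \cL^ih(0)=0\text{ for all }i<n.
\end{equation}

We next find $f\in\bar\cD$ with $\cL f(0)\neq0$.
Take $h\in\cD$ with $\bar h\in C_c^\infty(\Omega)$ and $\int\bar h\,ds=1$, and let $h_t$ be the limit of $e^{tL}h$.
The functions $\cL h_t$ are bounded uniformly in $t$, so the $h_t$ are uniformly Lipschitz near $0$.
By Lemma~\ref{lem:limit}(ii), $h_t\to1$ in $L^2$ as $t\to\infty$.
Hence $h_t(0)\neq0$ for large $t$.
The limit $f$ of $\int_0^te^{t'L}h\,dt'$ satisfies $\cL f=h_t-\bar h$, as required.
After an affine change of $f$, we have $f\sim x^2$ and $f'>0$ near $0$.

Repeatedly subtracting multiples of powers of $f$ and using \eqref{eq:order}, we see that every element of $\bar\cD$ has an asymptotic power series in $f$ at $0$.
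This applies to $f'^2$, whose series begins with $4f$.
Integrating $dx/df$ shows that $x/\sqrt f$ has an asymptotic power series in $f$.
Inverting, we find that $f$, and hence every element of $\bar\cD$, has an asymptotic power series in $x^2$.
Now
\[
 Ff'^3=\tfrac12f'(f'^2)'-f'^2\cL f\in\bar\cD.
\]
It follows that $F(x)+\gamma/x$ has an asymptotic power series containing only odd powers of $x$.

Let $\nu_0$ be $\nu$ with its atom at $0$ removed.
The contribution of $\nu_0$ on $[-1,0)$ to \eqref{eq:pick} is a constant minus $\int_{[-1,0)}(|t|+x)^{-1}d\nu_0$, and the remaining contribution is analytic at $0$.
Since the asymptotic series exists, monotone convergence applied to successive difference quotients shows that $\int|t|^{-n}d\nu_0<\infty$ for all $n\geqslant2$.
For $n\geqslant3$, the coefficient of $x^{n-1}$ is then $\int t^{-n}d\nu_0$.
This integral therefore vanishes for all odd $n\geqslant3$.

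Restrict $|t|^{-3}d\nu_0$ to the negative and to the positive half-line, and push both parts forward by $t\mapsto t^{-2}$.
The two resulting measures have the same moments.
The second has bounded support, because $\nu(\Omega)=0$, so they are equal.
Thus $\nu$ is symmetric, and the integral in \eqref{eq:pick} is odd.
Finally, $\alpha_0=0$ because the asymptotic series has no constant term.
\end{proof}

\begin{theorem}\label{thm:classical}
After a translation and possibly a reflection of $x$, one of the following holds, where $\alpha,\omega>0$ and $\gamma,\gamma'\geqslant0$:
\[
\begin{array}{c|c|c|c}
 \Omega & U'(x) & z & \Lambda_i\\ \hline
 \R & \alpha x & x & \alpha i\\
 (0,\infty) & \alpha x-\gamma/x & x^2 & 2\alpha i\\
 (0,\frac{\pi}{2\omega}) & \gamma'\omega\tan\omega x-\gamma\omega\cot\omega x & \cos2\omega x & 2\omega^2i(2i+\gamma+\gamma')
\end{array}
\]
In each case, the orthonormal polynomials $P_0,P_1,\ldots$ in $z$ form a basis of $L^2(e^{-U}dx)$, and $\cL P_i=-\Lambda_iP_i$.
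\end{theorem}

\begin{proof}
If $\Omega=\R$, then $\nu=0$.
If $\Omega=(0,\infty)$, then Lemma~\ref{lem:boundary} gives $\nu=\gamma\delta_0$ and $\alpha_0=0$.
In both cases $\alpha>0$, since $e^{-U}$ is integrable.

If $\Omega=(0,\ell)$, then $\nu$ is symmetric about both $0$ and $\ell$.
So it consists of a mass $\gamma$ at each even multiple of $\ell$ and a mass $\gamma'$ at each odd multiple.
With $\omega=\pi/(2\ell)$, the function $F$ therefore differs from the function in the table by an affine function.
The difference is odd about two distinct points, and so it vanishes.

In the variable $z$, the operator $\cL=\partial_x^2-U'\partial_x$ is the Hermite, Laguerre or Jacobi operator, respectively.
The last assertion is classical.
\end{proof}

In all three cases, $e^{-U}P_i'$ tends to zero at both ends of $\Omega$.
Since $r=e^{2U}$, the explicit formulas also give
\begin{equation}\label{eq:ends}
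 s^2r(s)\to0\quad(s\downarrow0),\qquad (1-s)^2r(s)\to0\quad(s\uparrow1).
\end{equation}

\section{From the limit to distance-regularity}\label{sec:proofs}

We keep the sequence and the notation of Section~\ref{sec:limit}.

\subsection{Convergence of the relation matrices}

\begin{lemma}\label{lem:spectral}
For each fixed $i$, we have $\lambda_i\to\Lambda_i$, and $\phi_i\to\pm P_i$ locally uniformly.
\end{lemma}

\begin{proof}
Consider sequences $f\in\cA$ with $\tau(f^2)\leqslant1$ and $\cE(f)\leqslant B$.
Replace $f$ outside $[s,1-s]$ by its values at the ends of that interval.
By Lemma~\ref{lem:curvature}(ii), its mirror and \eqref{eq:ends}, the limiting $L^2$ error tends to zero with $s$, uniformly in $f$.
The modified functions are bounded and asymptotically equicontinuous, by the proof of Lemma~\ref{lem:limit}.
Thus all such sequences converge in $L^2$, and their limits form a totally bounded set.

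The space $\bar\cD$ is infinite-dimensional, so the min--max principle shows that each $\lambda_i$ is bounded.
Hence the $\phi_i$ converge, in $L^2$ and locally uniformly, to an orthonormal system $(\Phi_i)$.
By total boundedness, $\bar\lambda_i=\lim\lambda_i$ tends to infinity with $i$.
For $h\in\cD$, we have
\[
 \Bigl\|h-\sum_{i<n}\tau(h\phi_i)\phi_i\Bigr\|_2^2\leqslant\cE(h)/\lambda_n.
\]
Since $\bar\cD$ is dense in $L^2$, the system $(\Phi_i)$ is complete.

Let $W=r^{-1}(P_l\,d\Phi_i/ds-\Phi_i\,dP_l/ds)$, so that $dW/ds=(\Lambda_l-\bar\lambda_i)P_l\Phi_i$.
Both $P_l$ and $\Phi_i$ satisfy \eqref{eq:limit-flux} with a right-hand side $h\in L^2$.
Hence $|W|\leqslant C\sqrt{s(1-s)}\,(|P_l|+|\Phi_i|)$.
As $P_l,\Phi_i\in L^2$, this bound has lower limit zero at both ends of $(0,1)$.
Thus $P_l$ and $\Phi_i$ are orthogonal unless $\Lambda_l=\bar\lambda_i$.
Both systems are orthonormal bases and the $\Lambda_l$ are strictly increasing, so the lemma follows.
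\end{proof}

The next lemma turns this approximate information into exact identities.

\begin{lemma}\label{lem:exact}
\begin{enumerate}
\item[(i)] For each fixed $h\geqslant1$, eventually $p_{1h}^{h+1}>0$ and $p_{1h}^l=0$ for all $l>h+1$.
\item[(ii)] $d^{-1}\log k_1\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:flux}, there are polynomials $u_j$ of degree $j$ with $u_j(0)=1$ and $\phi_i(j)=\sqrt{k_i}\,u_j(\lambda_i)$.
For each zero $\zeta$ of $u_j$, there is a non-zero function supported on $\{0,\ldots,j-1\}$ that satisfies $Lf=-\zeta f$ on that set.
Hence $\zeta$ is real, and Lemma~\ref{lem:curvature} gives
\begin{equation}\label{eq:zeros}
 u_j(\lambda)=\prod_{n=1}^j(1-\lambda/\zeta_n),\qquad \zeta_n\geqslant\frac1{4g_j}\qquad(0<j<d).
\end{equation}

(i) Write
\[
 \phi_1\phi_h=\sum_lC_l\phi_l,\qquad C_l=p_{1h}^l\sqrt{k_l/(k_1k_h)}.
\]
If $p_{1h}^l\neq0$, then $\sqrt{\lambda_l}\leqslant\sqrt{\lambda_1}+\sqrt{\lambda_h}$ by the triangle inequality.
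So the indices $l$ that occur are bounded.
By Lemma~\ref{lem:spectral}, the $C_l$ converge, up to sign, to the coefficients of $P_1P_h$ in the basis $(P_l)$.
Thus $\lim C_{h+1}\neq0$, and $C_l\to0$ for $l>h+1$.

Fix $l>h+1$.
Theorem~\ref{thm:classical} gives $\Lambda_l>\Lambda_1+\Lambda_h$.
By \eqref{eq:ends}, we can choose $s$ with $4s^2r(s)\Lambda_l<1$ at which none of $P_1,P_h,P_l$ vanishes.
Let $s_j\to s$.
By \eqref{eq:zeros}, eventually
\[
 0<u_j(\lambda_l)\leqslant u_j(\lambda_1+\lambda_h)\leqslant u_j(\lambda_1)u_j(\lambda_h).
\]
Consequently,
\[
 \sqrt{\frac{k_l}{k_1k_h}}\geqslant\frac{\phi_l(j)}{\phi_1(j)\phi_h(j)}>0,
\]
and the middle term has a non-zero limit.
Since $C_l\to0$, we obtain $p_{1h}^l\to0$.
Being an integer, $p_{1h}^l$ is eventually zero.

(ii) Let $s_j\to s$, where $s$ is small.
By \eqref{eq:zeros}, $\sqrt{k_1}\leqslant\phi_1(j)(1-4g_j\lambda_1)^{-d}$.
As $\phi_1(j)$ is bounded and $d\to\infty$,
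\[
 \lim d^{-1}\log k_1\leqslant-2\log\bigl(1-4s^2r(s)\Lambda_1\bigr).
\]
Let $s\downarrow0$ and use \eqref{eq:ends}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that no such $\varepsilon$ exists.
Then there is a sequence of schemes with $\max_j\mu_j\to0$, each of which violates the conclusion.
By Lemma~\ref{lem:exact}(i) with $h=1,2$, and Lemma~\ref{lem:local}, these schemes are eventually $P$-polynomial with respect to $A_1$.
So they are eventually non-elementary, and in particular they are not polygons.

Let $\theta_j$ and $\beta$ be as in Lemma~\ref{lem:local}.
By Proposition~\ref{prop:known}(i) and Lemma~\ref{lem:monotone}, the differences $\delta_j=\theta_j-\theta_{j+1}$ are non-zero integers with $|\delta_j|\leqslant2k_1$.
They satisfy
\[
 \delta_{j-1}+\delta_{j+1}=\beta\delta_j\qquad(1\leqslant j\leqslant d-2),
\]
so $\beta$ is rational.
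Suppose that a prime $p$ divides its denominator.
Then each of these $\delta_j$ has a neighbour $\delta_{j\pm1}$ of strictly smaller $p$-adic valuation.
Starting at $j=\lfloor(d-1)/2\rfloor$ and moving repeatedly to such a neighbour, we find that $2k_1\geqslant p^{\lfloor(d-1)/2\rfloor}$.
By Lemma~\ref{lem:exact}(ii), this is eventually false.
So $\beta$ is eventually an integer.

On the other hand, $\beta+1\to\Lambda_3/(\Lambda_2-\Lambda_1)=3$.
Hence eventually $\beta=2$, and the scheme is elementary by Proposition~\ref{prop:known}(ii).
This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
Let $t=\lceil2/\varepsilon\rceil$.
By Theorem~\ref{thm:main}, $m_e>\varepsilon v$.
By \cite[Theorem~1.1]{GreavesZhu}, $m_j^2\geqslant m_{j-1}m_{j+1}$ for $0<j<d$.
If $e\geqslant t$ and $m_{e-t}>m_e/2$, then unimodality gives $v>tm_e/2>v$, which is absurd.
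So $m_{e-t}\leqslant m_e/2$.
Log-concavity now gives $m_{j-t}/m_j\leqslant m_{e-t}/m_e\leqslant1/2$ for $t\leqslant j\leqslant e$.
The other inequality is proved in the same way.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:angle}]
Take $\rho=1$, so that $\lambda_1=1-\cos\vartheta$.
Put $\delta=\min_j(1-q_{1j}^j/m)=\min_j(b_j+c_j)$, and let $e$ and $t$ be as in Corollary~\ref{cor:growth}.
For $j<e$, we have $\mu_j\leqslant\mu_{j+1}$, and so Lemma~\ref{lem:curvature}(iii) gives
\[
 \delta\leqslant2b_j+3c_{j+1}\leqslant5w_j/\mu_j.
\]
Corollary~\ref{cor:growth} and unimodality give $s_j\leqslant2t\mu_j$ for these $j$.
Hence $g_j\leqslant20t^2/\delta$ for $j<e$, and the mirror bound holds for $j>e$.
Applying Lemma~\ref{lem:curvature}(ii) on both sides of $e$, we obtain
\[
 1\leqslant\tau\bigl((\phi_1-\phi_1(e))^2\bigr)\leqslant160t^2\lambda_1/\delta.
\]
Thus we may take $c=1/(160t^2)$.
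\end{proof}

\end{document}
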